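\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\tnorm}[1]{\lVert#1\rVert_{\mathbb{R}/\mathbb{Z}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Bounds for Szemer\'{e}di's Theorem without Nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Write $r_k(N)$ for the maximum size of a subset of $\{1,\ldots,N\}$ free of $k$-term arithmetic progressions. We give a short proof that for each $k\ge 3$ there is $c_k>0$ with
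\[r_k(N)\ll_k N\exp\big(-c_k\sqrt{\log\log N}\big).\]
This contains the theorem of Leng, Sah, and Sawhney. The proof uses no nilsequences and no inverse theorem for the Gowers norms. It combines Fourier analysis modulo a prime with standard sumset estimates and Schmidt's theorem on small fractional parts.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Write $r_k(N)$ for the maximum size of a subset of $[N]=\{1,\ldots,N\}$ containing no nonconstant arithmetic progression of length $k$. Roth \cite{Rot53} showed that $r_3(N)\ll N/\log\log N$. Heath-Brown \cite{Hea87} and Szemer\'edi \cite{Sze90} improved the saving to a power of $\log N$, and Kelley and Meka \cite{KM23} improved it to $\exp((\log N)^c)$; see Raghavan \cite{Rag26} for a recent refinement.

For general $k$, the estimate $r_k(N)=o(N)$ is Szemer\'edi's theorem \cite{Sze75}, and Gowers \cite{Gow01} obtained
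\[r_k(N)\ll_k N(\log\log N)^{-c_k}.\]
For $k=4$, Green and Tao saved a factor of $\exp(c\sqrt{\log\log N})$ in \cite{GT09} and a power of $\log N$ in \cite{GT17}. For all $k\ge5$, Leng, Sah, and Sawhney \cite{LSS24a} proved that
\begin{equation}\label{eq:LSS}
r_k(N)\ll_k N\exp(-(\log\log N)^{c_k})
\end{equation}
with some $c_k\in(0,1)$. They deduce this from their quasipolynomial inverse theorem for the Gowers norms \cite{LSS24b}, whose long proof rests in turn on Leng's equidistribution theory for nilsequences \cite{Len23}. A recent manuscript of OpenAI \cite{OAI26} gives the much stronger bound $r_k(N)\ll_k N\exp(-(\log N)^{c_k})$, again using \cite{LSS24b}. A short proof of Szemer\'edi's theorem through communication complexity has also just appeared \cite{CC26}; we have not examined it and make no claim about its bounds.

Our purpose is to prove \eqref{eq:LSS} directly. The argument gives slightly more.

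\begin{theorem}\label{thm:main}
For every $k\ge3$ there is $c_k>0$ such that, for $N\ge3$,
\[r_k(N)\ll_k N\exp\big(-c_k\sqrt{\log\log N}\big).\]
In particular, \eqref{eq:LSS} holds for every $k\ge5$ with any exponent less than $1/2$.
\end{theorem}

Apart from elementary facts, we quote four classical results: the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality (Proposition~\ref{prop:bsg}), Schmidt's theorem (Proposition~\ref{prop:schmidt}), and the generalized von Neumann inequality (Lemma~\ref{lem:von-neumann}). No local or global inverse theorem is assumed.

\subsection{Proof outline and techniques}\label{sub:outline}

\subsubsection{Dual functions in place of an inverse theorem}
As in \cite{Hea87,Sze90,GT09,LSS24a}, we look for a multiplicative density increment. We show that a progression-free set $A\subseteq[N]$ of density $\delta$ has density $(1+c)\delta$ on a progression of length $N^{(\delta/2)^{O_k(1)}}$.

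Among functions of mean $\delta$ that are bounded by $(1+c)\delta$, let $g$ be the closest to $\one_A$ in the $U^{k-1}$-norm. The dual function of $\one_A-g$ separates $\one_A$ from all of these functions. It therefore suffices to partition $[N]$ into long progressions on which this one dual function is nearly constant. This separation argument is in the spirit of the dense model theorems of Gowers \cite{Gow10} and of Reingold, Trevisan, Tulsiani, and Vadhan \cite{RTTV08}. It replaces the energy increment and the regular factors of \cite{LSS24a}.

\subsubsection{Schmidt-type problems for large spectra}
A dual function of order $s$ is a dual function of order $s-1$ with an extra weight of the shape $\mb{E}_y\Delta_{h_1}\cdots\Delta_{h_{s-1}}f(y)$. If the weight is nearly constant as $h$ runs over a grid of common difference $d$, then the order drops along progressions of difference $d$. Random sampling, in the manner of Croot and Sisask \cite{CS10}, lets us work with a few such grids. (For $U^3$ dual functions over finite fields, a related approximation appears in work of Peluse \cite{Pel26}.)

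After a Fourier expansion, the task is to find grids on which $d$ nearly annihilates the large spectrum of $\Delta_{h_1}\cdots\Delta_{h_r}f$, where $r=s-2$. Here we follow the plan of Gowers \cite{Gow01}: show that the large frequencies are locally affine in each $h_i$, deduce that they are locally polynomial in $h$, and apply Diophantine approximation. As in \cite{GT09,LSS24a}, Schmidt's theorem handles many polynomials at once with only a polynomial loss in the exponent.

\subsubsection{Bogolyubov's argument with a majorant}\label{sub:majorant}
The difficulty lies in the first step of that plan. Fix all variables but one, say $t$, and let $\mu(t,\xi)=|\wh{\Delta_ta}(\xi)|^2$, where $a$ is the derivative of $f$ in the fixed directions. The set where $\mu$ is large splits into pieces $B$ of small doubling. Bogolyubov's method \cite{Bog39}, applied to $\one_B*\one_{-B}*\one_B*\one_{-B}$, shows that $B$ is locally linear along a Bohr set. However, it gives no control on how that Bohr set depends on the fixed variables.

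We use $\mu*\one_{-B}*\one_B*\one_{-B}$ instead. This is still large at the origin, because $\mu$ is nonnegative and large on $B$. The Fourier transform of $\mu$ at $(\theta,x)$ is $|\wh{\Delta_xa}(\theta)|^2$, so the Bohr set can now be generated by the large spectra of $\Delta_xa$ for a few random $x$. These are spectra of the original kind with one variable fewer, and we can induct.

To our knowledge this device and the resulting induction are new. The energy bound that produces the pieces $B$ is from \cite[Section~6]{Gow01}. The use of random characters to separate frequencies is from \cite{Gow01,GT08}.

\subsection{Organization and notation}\label{sub:notation}
Section~\ref{sec:spectra} treats large spectra, Section~\ref{sec:dual} treats dual functions, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:main}.

Implied constants depend only on their subscripts. The parameters $C,H,L,N,Q,R$ are positive integers, $p$ is a prime, $e_p(x)=e^{2\pi ix/p}$, and $\tnorm{\cdot}$ is the distance to the nearest integer. For $f\colon\mb{F}_p\to[-1,1]$ put
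\[\Delta_xf(y)=f(y)f(y+x),\qquad\wh f(\xi)=\mb{E}_yf(y)e_p(-\xi y),\qquad\Spec_\eps(f)=\{\xi\colon|\wh f(\xi)|\ge\eps\}.\]
By Parseval's identity, $|\Spec_\eps(f)|\le\eps^{-2}$. For a vector $h$ and a set of indices $\omega$ we write $h(\omega)=\sum_{i\in\omega}h_i$.

A \emph{grid} of side $L$ and difference $d_P\ge1$ is a set $P=h+d_P\cdot[L]^R\subseteq\mb{Z}^R$. An interval of length $dL$ splits into progressions of length $L$ and difference $d$. Hence $[H]^R$ can be tiled by grids of side $L$ and difference $d$, leaving out a fraction of at most $RdL/H$.

\section{Schmidt's problem for large spectra}\label{sec:spectra}

We work with the following generalization of an iterated derivative.

\begin{definition}\label{def:product}
A \emph{product of order $r$} is a family $F=(F_h)_{h\in\mb{Z}^R}$ of functions on $\mb{F}_p$ of the form
\[F_h(y)=\prod_{\omega\subseteq I}f_\omega(y+h(\omega)),\]
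where the \emph{index set} $I\subseteq[R]$ has size $r$ and $f_\omega\colon\mb{F}_p\to[-1,1]$.
\end{definition}

For $i\in I$, grouping the factors according to whether $i\in\omega$ gives
\begin{equation}\label{eq:split}
F_h(y)=a_h(y)b_h(y+h_i),
\end{equation}
where $a$ and $b$ are products of order $r-1$ with index set $I\setminus\{i\}$. For each fixed $x$, the family $(\Delta_xa_h)_h$ is also such a product. The goal of this section is the next lemma.

\begin{lemma}\label{lem:spectra}
For each $r\ge0$ there is $C$ with the following property. Let $L,Q\ge2$, $R\le Q$, $H\ge L^{Q^C}$, and $H\le p\le QH$. Let $\mc{F}$ be a collection of at most $Q$ products of order $r$. Then there are disjoint grids of side $L$ in $[H]^R$ such that all but a $1/Q$ fraction of $h\in[H]^R$ lie in one of these grids $P$ and satisfy
\begin{equation}\label{eq:annihilate}
\tnorm{d_P\xi/p}\le\frac1{QL}\qquad\text{for all }F\in\mc{F}\text{ and }\xi\in\Spec_{1/Q}(F_h).
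\end{equation}
\end{lemma}

\subsection{Polynomial frequencies}
The following theorem is due to Schmidt \cite{Sch77} for squares, and its dependence on $T$ was worked out by Green and Tao \cite[Proposition~A.2]{GT09}. For general powers it follows from Lyall and Magyar \cite[Proposition~B.2]{LM11}; see the statement in \cite[Theorem~C]{CLR13}.

\begin{prop}\label{prop:schmidt}
For each $j\ge1$ there is $c_j>0$ such that, for all $\alpha_1,\ldots,\alpha_T\in\mb{R}$ and all integers $U\ge1$,
\[\min_{u\in[U]}\max_{i\in[T]}\tnorm{u^j\alpha_i}\ll_jTU^{-c_j/T^2}.\]
\end{prop}

The usual induction on the degree (compare \cite{Gow01,GT09,LSS24a}) now handles frequencies that depend polynomially on $h$.

\begin{lemma}\label{lem:polynomial}
For each $r\ge0$ there is $C$ with the following property. Let $L,Q\ge2$, $R\le Q$, and $H\ge L^{Q^C}$. Consider at most $Q$ real polynomials $\phi$ in $R$ variables, of degree at most $r$. Then there are disjoint grids $P\subseteq[H]^R$ of side $L$, covering all but a $1/Q$ fraction of $[H]^R$, such that $\tnorm{d_P\phi(n)}\le1/(QL)$ for every $\phi$, every $P$, and every $n\in P$.
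\end{lemma}

\begin{proof}
We start the induction at $r=-1$, where the polynomials vanish and a tiling with difference $1$ works. Let $r\ge0$, let $C'$ be the constant for $r-1$, and put
\[H'=L^{(2Q)^{C'}},\qquad\tau=(2L)^{-1}(QH')^{-r-1}.\]
The polynomials have at most $Q^{r+1}$ coefficients $\alpha$ of degree $r$ in total. By Proposition~\ref{prop:schmidt} there is $u\le L^{Q^{O_r(1)}}$ with $\tnorm{u^{r+1}\alpha}\le\tau$ for all of them. If $C$ is large, we can tile all but a $1/(2Q)$ fraction of $[H]^R$ by grids $h+u\cdot[H']^R$.

Fix one such grid. For $n\in[H']^R$, the degree $r$ part of the polynomial $n\mapsto u\phi(h+un)$ is within $(QH')^r\tau$ of an integer. Apply the inductive hypothesis on $[H']^R$, with parameter $2Q$, to the lower degree parts. Each resulting grid $P'$ has $d_{P'}\le H'$, so for $n\in P'$ we have
\[\tnorm{ud_{P'}\phi(h+un)}\le H'(QH')^r\tau+\frac1{2QL}=\frac1{QL}.\]
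The grids $h+u\cdot P'$ are as required.
\end{proof}

To find polynomial structure it is enough to look along lines. An \emph{affine map} below is a map $n\mapsto\xi_0+n\lambda$ with $\xi_0,\lambda\in\mb{F}_p$.

\begin{lemma}\label{lem:interpolate}
Let $r\ge1$, $M\ge2$, $L\le p$, and $S\subseteq[L]^r\times\mb{F}_p$. Suppose that the part of $S$ above each axis-parallel line in $[L]^r$ is covered by the graphs of $M$ affine maps. Then all but at most $L^r/M$ points of $S$ are covered by the graphs of $M^{O_r(1)}$ polynomials over $\mb{F}_p$ of degree at most $r$.
\end{lemma}

\begin{proof}
The hypothesis passes to subsets and implies $|S|\le ML^r$. By greedy removal, it suffices to show that if $|S|>L^r/M$ then one polynomial covers $M^{-O_r(1)}L^r$ points.

Number the affine maps on each line, and label each point of $S$ by the number of a map covering it in each of the $r$ directions. Some label in $[M]^r$ occurs at least $M^{-r-1}L^r$ times. The points with this label form the graph of a function $\phi\colon Y\to\mb{F}_p$, with $Y\subseteq[L]^r$, which agrees with an affine map on every axis-parallel line.

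Choose $u,v,n\in[L]^r$ independently and uniformly. By H\"older's inequality, applied once in each coordinate, we have $\prod_i\{u_i,v_i,n_i\}\subseteq Y$ with probability at least $\alpha=M^{-(r+1)3^r}$. If $L\le2r/\alpha$, then covering a single point is enough. Otherwise we can fix $u,v$, with $u_i\ne v_i$ for all $i$, so that the inclusion holds for at least $\alpha L^r/2$ values of $n$. For these $n$, interpolating in one coordinate at a time gives
\[\phi(n)=\sum_{z\in\prod_i\{u_i,v_i\}}\phi(z)\prod_{i=1}^r\frac{n_i-z_i'}{z_i-z_i'},\qquad\text{where }z_i'=u_i+v_i-z_i.\]
The right side is a polynomial in $n$ of degree at most $r$.
\end{proof}

\subsection{The spectrum along a line}
We use the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality in the following combined form; see \cite[Sections~2.5 and~6.5]{TV06}. Here $iB$ denotes the $i$-fold sumset.

\begin{prop}\label{prop:bsg}
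There is an absolute constant $C$ such that the following holds for $0<\alpha\le1/2$. If a finite subset $B_0$ of an abelian group contains at least $\alpha|B_0|^3$ solutions to $z_1+z_2=z_3+z_4$, then some $B\subseteq B_0$ satisfies $|B|\ge\alpha^C|B_0|$ and $|iB-jB|\le\alpha^{-C(i+j)}|B|$ for all $i,j\ge0$.
\end{prop}

The next lemma carries out the idea of Section~\ref{sub:majorant}. It is important that the exceptional set $\Omega$ does not depend on $d$.

\begin{lemma}\label{lem:line}
For each $\eps\in(0,1/2]$ there are positive integers $m\ll\log(1/\eps)$ and $M$, with $\eps^{-1}\le M\le\eps^{-O(1)}$, such that the following holds. Let $a,b\colon\mb{F}_p\to[-1,1]$ and $F_t(y)=a(y)b(y+t)$. Choose $x_1,\ldots,x_m\in\mb{F}_p$ independently and uniformly, and let
\[X=\{\sigma_1x_1+\cdots+\sigma_mx_m\colon\sigma\in\{-1,0,1\}^m\}.\]
There is a set $\Omega=\Omega(a,b;x_1,\ldots,x_m)\subseteq\mb{F}_p$ with $\mb{E}|\Omega|\le\eps p$ and the following property. Whenever $d,L\ge1$ satisfy
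\begin{equation}\label{eq:test}
\tnorm{d\theta/p}\le\frac1{ML}\qquad\text{for all }x\in X\text{ and }\theta\in\Spec_{1/M}(\Delta_xa),
\end{equation}
and $t_0\in\mb{F}_p$, the set
\[\{(n,\xi)\in[L]\times\mb{F}_p\colon t_0+nd\notin\Omega,\ \xi\in\Spec_\eps(F_{t_0+nd})\}\]
is covered by the graphs of $M$ affine maps.
\end{lemma}

\begin{proof}
For functions on $\mb{F}_p^2$ we use the normalizations
\[\wh\nu(\theta,x)=\frac1p\sum_{t,\xi}\nu(t,\xi)e_p(-\theta t-x\xi),\qquad\nu*\nu'(z)=\frac1p\sum_{z'}\nu(z')\nu'(z-z').\]
This transform is unitary for counting measure, takes convolutions to products, and satisfies
\begin{equation}\label{eq:inversion}
\sum_\xi\nu(t,\xi)e_p(-x\xi)=\sum_\theta\wh\nu(\theta,x)e_p(\theta t).
\end{equation}
Call $\nu$ a \emph{kernel} if $\nu\ge0$ and $\sum_\xi\nu(t,\xi)\le1$ for every $t$. A convolution of kernels is a kernel. By \eqref{eq:inversion} and Parseval's identity, every kernel satisfies
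\begin{equation}\label{eq:kernel}
\sum_\theta|\wh\nu(\theta,x)|^2\le1\qquad\text{for every }x.
\end{equation}
Call a subset of $\mb{F}_p^2$ a \emph{graph} if it has at most one point above each $t$. The indicator of a graph is a kernel, and so is $\mu(t,\xi)=|\wh{F_t}(\xi)|^2$. We have
\[\sum_\xi\mu(t,\xi)e_p(-x\xi)=\mb{E}_yF_t(y)F_t(y+x)=\mb{E}_y\Delta_xa(y)\Delta_xb(y+t).\]
Thus $\wh\mu(\theta,x)=\ol{\wh{\Delta_xa}(\theta)}\,\wh{\Delta_xb}(\theta)$, and in particular
\begin{equation}\label{eq:mu}
\sum_\theta|\wh\mu(\theta,x)|\le1\qquad\text{and}\qquad|\wh\mu(\theta,x)|\le|\wh{\Delta_xa}(\theta)|.
\end{equation}
The parameters $K,\gamma,\kappa,m,M$ below are chosen in that order and depend only on $\eps$.

\medskip\noindent\textbf{Step 1: Pieces of small doubling.}
Let $S=\{(t,\xi)\colon\mu(t,\xi)\ge\eps^2\}$, so that $|S|\le\eps^{-2}p$. If $B_0\subseteq S$ is a graph of size at least $\eps p/2$, then \eqref{eq:mu} gives
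\[\frac{\eps^3}2\le\frac1p\sum_{z\in B_0}\mu(z)\le\mb{E}_x\max_\theta|\wh{\one_{B_0}}(\theta,x)|\le\Big(\frac1p\sum_{\theta,x}|\wh{\one_{B_0}}(\theta,x)|^4\Big)^{1/4}.\]
The quantity in parentheses is $p^{-3}$ times the number of solutions to $z_1+z_2=z_3+z_4$ in $B_0$. Since $|B_0|\le p$, Proposition~\ref{prop:bsg} gives a graph $B\subseteq B_0$ with
\[|B|\ge p/K\qquad\text{and}\qquad|iB-jB|\le K^{i+j}|B|\quad(i,j\ge0),\]
where $K=\eps^{-O(1)}$. Remove $B$ from $S$ and repeat for as long as possible. We obtain at most $K\eps^{-2}$ \emph{pieces} $B$, which cover $S$ except above a set $\Omega_0$ of fewer than $\eps p/2$ values of $t$.

Fix a piece $B$. Since $B$ is a graph, the sums of a point of $B$ and a point above a given $t$ are all distinct. Comparing with $|(i+1)B-jB|$, we see that
\begin{equation}\label{eq:fiber}
iB-jB\text{ has at most }K^{i+j+1}\text{ points above any }t.
\end{equation}
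Let $\beta=\one_{-B}*\one_B*\one_{-B}$. By Cauchy--Schwarz, there are at least $|B|^4/|2B|\ge K^{-5}p^3$ triples in $B$ with $z_1-z_2+z_3\in B$. Hence
\begin{equation}\label{eq:origin}
\mu*\beta(0,0)=p^{-3}\sum_{z_1,z_2,z_3\in B}\mu(z_1-z_2+z_3)\ge\gamma:=\eps^2K^{-5}.
\end{equation}

\medskip\noindent\textbf{Step 2: The part of $\mu$ on translates of $B$.}
Start with $\mu_2=\mu$. While some translate $z+B$ has $\mu_2$-mass greater than $\kappa p$, set $\mu_2$ to zero on that translate. The total mass of $\mu$ is at most $p$, so the set $Z$ of points $z$ used has size at most $1/\kappa$. We end with a sum of kernels $\mu=\mu_1+\mu_2$ in which $\mu_2*\one_{-B}\le\kappa$ everywhere and $\mu_1*\beta$ is supported on
\[\Sigma=Z+2B-2B.\]
Put $q(x)=\big(\sum_\theta|\wh{\mu_2}(\theta,x)\wh{\one_B}(\theta,x)|^2\big)^{1/2}$. Since $|\wh\beta|=|\wh{\one_B}|^3$, Cauchy--Schwarz and \eqref{eq:kernel} give
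\begin{equation}\label{eq:beta}
\sum_\theta|\wh\beta(\theta,x)|\le1\qquad\text{and}\qquad\sum_\theta|\wh{\mu_2}(\theta,x)\wh\beta(\theta,x)|\le q(x)\le1.
\end{equation}
Moreover, $\mb{E}_{x\in\mb{F}_p}q(x)^2=p^{-1}\sum_z(\mu_2*\one_{-B})(z)^2\le\kappa$.

\medskip\noindent\textbf{Step 3: The random choice.}
Write $\mb{E}_{x\sim X}$ for the average of a function of $x=\sum_j(\sigma_j-\sigma_j')x_j\in X$ over all $\sigma,\sigma'\in\{0,1\}^m$. Define
\[w(\xi)=\mb{E}_{x\sim X}e_p(-x\xi)=\prod_{j=1}^m\cos^2(\pi x_j\xi/p),\qquad|\xi|_X=\Big(\sum_{j=1}^m\sin^2(\pi x_j\xi/p)\Big)^{1/2}.\]
Then $w(0)=1$ and $0\le w(\xi)\le\exp(-|\xi|_X^2)$. Also $|\xi\pm\xi'|_X\le|\xi|_X+|\xi'|_X$, since $|\sin|$ is even and subadditive. Let $V=\{v\colon(0,v)\in2\Sigma-\Sigma\}$, which has size at most $\kappa^{-3}K^{13}$ by \eqref{eq:fiber}. We want $x_1,\ldots,x_m$ to satisfy
\begin{equation}\label{eq:events}
\mb{E}_{x\sim X}q(x)\le\gamma/4\qquad\text{and}\qquad|v|_X^2>m/4\quad\text{for all }v\in V\setminus\{0\}.
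\end{equation}

When $\sigma\ne\sigma'$ the point $x$ is uniform in $\mb{F}_p$, so $\mb{E}_{x\sim X}q(x)$ has expectation at most $2^{-m}+\sqrt\kappa$. For $v\ne0$, the quantity $|v|_X^2$ is a sum of $m$ independent variables in $[0,1]$ of mean $1/2$. By the inequalities of Markov and Hoeffding, \eqref{eq:events} fails with probability at most
\[4\gamma^{-1}(2^{-m}+\sqrt\kappa)+\kappa^{-3}K^{13}e^{-m/8}.\]
Choose $\kappa=\eps^{O(1)}$ and then $m\ll\log(1/\eps)$ so that this is at most $\eps^3/(2K)$ and $m\ge36\log(2/\gamma)$. With probability at least $1-\eps/2$, \eqref{eq:events} then holds for every piece. In that case put $\Omega=\Omega_0$. Otherwise put $\Omega=\mb{F}_p$, which makes the conclusion vacuous. Thus $\mb{E}|\Omega|\le\eps p$, and we may assume \eqref{eq:events} from now on.

\medskip\noindent\textbf{Step 4: Finding a slope.}
Suppose that $d,L$ satisfy \eqref{eq:test}, with $M\ge8\pi/\gamma$. For a kernel $\nu$ define
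\[\Phi_\nu(t)=\sum_\xi(\nu*\beta)(t,\xi)w(\xi)=\mb{E}_{x\sim X}\sum_\theta\wh\nu(\theta,x)\wh\beta(\theta,x)e_p(\theta t),\]
where the second equality is \eqref{eq:inversion}. By \eqref{eq:origin} and positivity, $\Phi_\mu(0)\ge\gamma$. Let $n\in[L]$. For all $x\in X$ and all $\theta$ we have
\[|\wh\mu(\theta,x)|\,|e_p(\theta nd)-1|\le2\pi/M\le\gamma/4.\]
This follows from \eqref{eq:test} if $\theta\in\Spec_{1/M}(\Delta_xa)$, and from \eqref{eq:mu} otherwise. Hence $\Phi_\mu(nd)\ge3\gamma/4$ by \eqref{eq:beta}. By \eqref{eq:beta} and \eqref{eq:events} we also have $\Phi_{\mu_2}(nd)\le\gamma/4$, and therefore $\Phi_{\mu_1}(nd)\ge\gamma/2$.

Since $\mu_1*\beta$ is a kernel supported on $\Sigma$, there is $\lambda_n$ with $(nd,\lambda_n)\in\Sigma$ and $w(\lambda_n)\ge\gamma/2$. In particular $|\lambda_n|_X^2\le\log(2/\gamma)\le m/36$. For $n<L$, the element $v=\lambda_n+\lambda_1-\lambda_{n+1}$ lies in $V$ and has $|v|_X^2\le m/4$, so $v=0$ by \eqref{eq:events}. We conclude that
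\[(nd,n\lambda_1)\in\Sigma\qquad\text{for all }n\in[L].\]

If now $n\in[L]$ and $(t_0+nd,\xi)\in B$, then $(t_0,\xi-n\lambda_1)\in B-\Sigma$. By \eqref{eq:fiber} this leaves at most $K^6/\kappa$ values for $\xi-n\lambda_1$. So each piece needs at most $K^6/\kappa$ affine maps, and it remains to take $M\ge K^7\eps^{-2}\kappa^{-1}$.
\end{proof}

\subsection{Induction on the order}

\begin{proof}[Proof of Lemma~\ref{lem:spectra}]
If $r=0$, then $F_h$ does not depend on $h$ and there are at most $Q^3$ frequencies $\xi$ in total. Apply Lemma~\ref{lem:polynomial}, with parameter $Q^3$, to the constants $\xi/p$.

Let $r\ge1$, put $\eps=1/(4rQ^3)$, and take $m,M$ from Lemma~\ref{lem:line}. We will discard four sets of points, each making up at most a $1/(4Q)$ fraction of $[H]^R$.

\medskip\noindent\textbf{Step 1: Affine along lines.}
For each $F\in\mc{F}$ and each $i$ in its index set, factor $F$ as in \eqref{eq:split}. Discard $h$ if $h_i\in\Omega(a_h,b_h;x_1,\ldots,x_m)$ for some such pair $(F,i)$. Since $a_h$ and $b_h$ do not depend on $h_i$, the expected fraction discarded is at most $rQ\cdot\eps p/H\le1/(4Q)$. Fix $x_1,\ldots,x_m$ for which this bound holds.

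As $(F,i)$ and $x\in X$ vary, we obtain at most $3^mrQ$ products $(\Delta_xa_h)_h$ of order $r-1$. Apply the inductive hypothesis to them, with parameter $Q_1=3^mrQM=Q^{O_r(1)}$ and a side $L'$ to be chosen. Discard the points at which its conclusion fails, and call the remaining points \emph{good}. If $h$ is good and lies in the grid $P'$, then \eqref{eq:test} holds with $(a,d,L)=(a_h,d_{P'},L')$ for every pair $(F,i)$.

\medskip\noindent\textbf{Step 2: Polynomial on grids.}
Fix one of the grids $P'=h^0+d\cdot[L']^R$, and fix $F\in\mc{F}$ with index set $I$. Writing $n_I=(n_i)_{i\in I}$, let
\[S=\{(n_I,\xi)\colon n\in[L']^R,\ h^0+dn\text{ is good},\ \xi\in\Spec_{1/Q}(F_{h^0+dn})\}.\]
Consider a line in $[L']^I$ in direction $i$. Along it the functions $a_h,b_h$ are fixed. If $S$ has any point above this line, then \eqref{eq:test} holds for $a_h$, and every such point has $h_i^0+dn_i\notin\Omega$. By Lemma~\ref{lem:line}, the part of $S$ above the line is covered by $M$ affine maps.

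Lemma~\ref{lem:interpolate} now covers all but $(L')^r/M$ points of $S$ by $M^{O_r(1)}$ polynomials. Discard $h^0+dn$ if an uncovered point lies above $n_I$. Taken over all $F$, this removes a fraction of at most $Q/M\le1/(4Q)$ of $P'$.

Lift the polynomials to have integer coefficients. We then have at most $Q_2$ polynomials $\phi$ of degree at most $r$, where $4Q\le Q_2\le Q^{O_r(1)}$ and $Q_2$ depends only on $r$ and $Q$. For every surviving $h=h^0+dn$ and every $F\in\mc{F}$, each $\xi\in\Spec_{1/Q}(F_h)$ is congruent modulo $p$ to some $\phi(n)$.

\medskip\noindent\textbf{Step 3: Refining the grids.}
Take $L'=L^{Q_2^{C'}}$, where $C'$ is the constant of Lemma~\ref{lem:polynomial}. Apply that lemma on $[L']^R$, with parameter $Q_2$, to the polynomials $d\phi/p$, and discard the points it leaves uncovered. Each resulting grid $P''$ gives a grid $P=h^0+d\cdot P''$ of side $L$ and difference $dd_{P''}$, and \eqref{eq:annihilate} holds at every surviving point of $P$.

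Finally, Step~1 required $H\ge(L')^{Q_1^{O_r(1)}}=L^{Q^{O_r(1)}}$, which holds when $C$ is large.
\end{proof}

\section{Schmidt's problem for dual functions}\label{sec:dual}

We now show that dual functions are nearly constant on long progressions.

\begin{definition}\label{def:dual}
A \emph{dual function of order $s\ge1$ and range $H$} is a function on $\mb{Z}$ of the form
\[D(x)=\mb{E}_{h\in[H]^s}\prod_{\emptyset\ne\omega\subseteq[s]}f_\omega(x+h(\omega)),\qquad f_\omega\colon\mb{Z}\to[-1,1].\]
\end{definition}

\begin{lemma}\label{lem:dual}
For each $s\ge1$ there is $C$ with the following property. Let $L,Q\ge2$, $H\ge L^{Q^C}$, and $N\ge H/Q$. Let $D$ be the arithmetic mean of at most $Q$ dual functions of order $s$ and range $H$. Then there are a partition of $[N]$ into arithmetic progressions of length at least $L$, and a function $D^\ast$ constant on each of them, such that
\[\mb{E}_{x\in[N]}|D(x)-D^\ast(x)|\le1/Q.\]
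\end{lemma}

\begin{proof}
We induct on $s$. It is enough to obtain an error of $O_s(1/Q)$, since we may then replace $Q$ by a constant multiple and enlarge $C$. By cutting $[N]$ into intervals and translating, we may assume that $H/Q\le N\le4H/Q$. By repeating each term $Q^2$ times, we may write $D=\mb{E}_{j\in[J]}D_j$ with $Q^2\le J\le Q^3$, where $D_j$ is the dual function formed from functions $f_{j,\omega}$.

Let $r=s-1$. In $D_j(x)$, substitute $y=x+h_s$ and replace the range $x+[H]$ of $y$ by $[H]$. For $x\in[N]$ this gives
\[D_j(x)=\mb{E}_{h\in[H]^r}K_j(h)W_j(x,h)+O(1/Q),\]
where
\[K_j(h)=\mb{E}_{y\in[H]}\prod_{\omega\subseteq[r]}f_{j,\omega\cup\{s\}}(y+h(\omega)),\qquad W_j(x,h)=\prod_{\emptyset\ne\omega\subseteq[r]}f_{j,\omega}(x+h(\omega)).\]
If $s=1$, the main term does not depend on $x$, and we are done because $N\ge L$. So let $s\ge2$, and put $Q_1=2sQ^3$ and $H'=L^{Q_1^{C'}}$, where $C'$ is the constant for $s-1$.

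\medskip\noindent\textbf{Step 1: Sampling.}
Let $R=rJ$ and divide the coordinates of $[H]^R$ into $J$ blocks of size $r$. From now on, regard $K_j$ and $W_j(x,\cdot)$ as functions on $[H]^R$ that depend only on the $j$th block. For uniform $h$, the variables $K_j(h)W_j(x,h)$ are independent and lie in $[-1,1]$. Their mean has variance at most $1/J\le Q^{-2}$, so
\begin{equation}\label{eq:sample}
\mb{E}_{h\in[H]^R}\big|D(x)-\mb{E}_{j\in[J]}K_j(h)W_j(x,h)\big|\ll1/Q\qquad\text{for every }x\in[N].
\end{equation}

\medskip\noindent\textbf{Step 2: Freezing the weights.}
Take a prime $sH<p\le2sH$ and identify $\mb{F}_p$ with $[p]$. All arguments $y+h(\omega)$ in $K_j$ lie in $[p]$. After multiplying $f_{j,\{s\}}$ by $\one_{[H]}$, we can therefore write $K_j(h)=(p/H)\mb{E}_{y\in\mb{F}_p}F_{j,h}(y)$ for a product $F_j$ of order $r$. For each coordinate $i$ in the $j$th block, the factorization \eqref{eq:split} gives
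\begin{equation}\label{eq:expansion}
K_j(h)=\frac pH\sum_\xi\ol{\wh{a_h}(\xi)}\,\wh{b_h}(\xi)e_p(\xi h_i).
\end{equation}
Apply Lemma~\ref{lem:spectra}, with parameter $Q_1$ and side $H'$, to the $R$ products $a$ arising in this way. This is allowed when $C$ is large. The union $\mc{U}$ of the resulting grids contains at least half of $[H]^R$.

Choose one of the grids $P$ uniformly at random, and then choose $h,h'\in P$ independently and uniformly. We claim that
\begin{equation}\label{eq:freeze}
\mb{E}|K_j(h)-K_j(h')|\ll_s1/Q\qquad\text{for every }j.
\end{equation}
By changing the $r$ coordinates of the $j$th block one at a time, it suffices to compare $K_j(h)$ with $K_j(h'')$, where $h''$ is $h$ with a single coordinate $h_i$ replaced by $h_i'$. Both $h$ and $h''$ are uniform on $\mc{U}$, and they have the same Fourier coefficients in \eqref{eq:expansion}.

By Parseval's identity, the part of \eqref{eq:expansion} with $\xi\notin\Spec_{1/Q}(a_h)$ has mean square $O_s(Q^{-2})$ as $h_i$ ranges over $\mb{F}_p$. Since $p\ll_sH$ and $|\mc{U}|\ge H^R/2$, it also has mean square $O_s(Q^{-2})$ over $\mc{U}$. For the remaining part, note that $\sum_\xi|\wh{a_h}(\xi)\wh{b_h}(\xi)|\le1$ and that $h_i-h_i'=nd_P$ with $|n|<H'$. With probability at least $1-2/Q_1$, the point $h$ satisfies the conclusion of Lemma~\ref{lem:spectra}, and then this part changes by $O_s(1/Q_1)$. Otherwise it changes by $O_s(1)$. This proves \eqref{eq:freeze}.

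\medskip\noindent\textbf{Step 3: Lowering the order.}
Restricting \eqref{eq:sample} to $h\in\mc{U}$ costs a factor of at most $2$. Together with \eqref{eq:freeze}, this gives
\[\mb{E}_{P,h,h'}\mb{E}_{x\in[N]}\big|D(x)-\mb{E}_{j\in[J]}K_j(h')W_j(x,h)\big|\ll_s1/Q.\]
Move the average over $h$ inside the absolute value. We can then fix $P=h^0+d\cdot[H']^R$ and $h'$ so that
\[\mb{E}_{x\in[N]}|D(x)-D'(x)|\ll_s1/Q,\qquad\text{where }D'(x)=\mb{E}_{j\in[J]}K_j(h')\,\mb{E}_{h\in P}W_j(x,h).\]
If $z\in\mb{Z}^r$ is the $j$th block of $h^0$, then for all integers $x_0$ and $n$,
\[\mb{E}_{h\in P}W_j(x_0+dn,h)=\mb{E}_{u\in[H']^r}\prod_{\emptyset\ne\omega\subseteq[r]}f_{j,\omega}\big(x_0+z(\omega)+d(n+u(\omega))\big).\]
As a function of $n$, this is a dual function of order $s-1$ and range $H'$. The constant $K_j(h')\in[-1,1]$ can be absorbed into one of its factors. Thus $n\mapsto D'(x_0+dn)$ is the mean of $J\le Q_1$ such dual functions.

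Since $P\subseteq[H]^R$, we have $d\le2H/H'$. So each residue class modulo $d$ has at least $\lfloor H'/(2Q)\rfloor\ge H'/Q_1$ elements in $[N]$. Applying the inductive hypothesis to $D'$ on each class, with parameter $Q_1$, gives the partition and the function $D^\ast$.
\end{proof}

\section{Completing the proof}\label{sec:proof}

\subsection{Preliminaries for density increment}\label{sub:preliminaries}

\begin{definition}\label{def:gowers}
For real functions on $\mb{F}_p$, the Gowers norm and the progression count are given by
\[\snorm{f}_{U^s}^{2^s}=\mb{E}_{x\in\mb{F}_p,\,h\in\mb{F}_p^s}\prod_{\omega\subseteq[s]}f(x+h(\omega)),\qquad\Lambda_k(f_1,\ldots,f_k)=\mb{E}_{x,y\in\mb{F}_p}\prod_{i=1}^kf_i(x+(i-1)y).\]
We abbreviate $\Lambda_k(f,\ldots,f)$ to $\Lambda_k(f)$ and write $\langle f,g\rangle=\mb{E}_{x\in\mb{F}_p}f(x)g(x)$.
\end{definition}

The first bound below is trivial. The second is the generalized von Neumann inequality, which comes from repeated use of Cauchy--Schwarz; see \cite[Theorem~3.2]{Gow01} or \cite[Lemma~11.4]{TV06}.

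\begin{lemma}\label{lem:von-neumann}
If $p>k\ge3$ and $f_1,\ldots,f_k\colon\mb{F}_p\to[-1,1]$, then for every $i$,
\[|\Lambda_k(f_1,\ldots,f_k)|\le\mb{E}_x|f_i(x)|\qquad\text{and}\qquad|\Lambda_k(f_1,\ldots,f_k)|\le\snorm{f_i}_{U^{k-1}}.\]
\end{lemma}

\subsection{Best approximation and density increment}\label{sub:increment}

\begin{lemma}\label{lem:increment}
Let $k\ge3$ and $c=1/(100k^2)$. There is $C=C(k)$ such that every $A\subseteq[N]$ of density $\delta>0$ satisfies one of the following:
\begin{itemize}
\item $N\le\exp((2/\delta)^C)$;
\item $A$ contains a nonconstant $k$-term arithmetic progression;
\item $A$ has density at least $(1+c)\delta$ on an arithmetic progression in $[N]$ of length at least $N^{(\delta/2)^C}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} given Lemma~\ref{lem:increment}]
Let $A\subseteq[N]$ have density $\delta>0$ and contain no nonconstant $k$-term progression. As long as the third alternative holds, pass to the progression it provides and rescale that progression to an interval. The density is multiplied by at least $1+c$ each time, so we reach the first alternative after $j\ll_k\log(1/\delta)$ steps. All densities along the way are at least $\delta$, and hence
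\[(\delta/2)^{Cj}\log N\le(2/\delta)^C.\]
Therefore $\log\log N\ll_k(\log(2/\delta))^2$, which is the theorem.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:increment}]
Suppose that $C$ is large and that all three alternatives fail. Let $s=k-1$, take a prime $2N<p\le4N$, and view $[N]$ as a subset of $\mb{F}_p$. Let $\mc{G}$ be the set of functions $g\colon\mb{F}_p\to[0,1]$ that are supported on $[N]$ and satisfy
\[\sum_xg(x)=\delta N\qquad\text{and}\qquad g\le(1+c)\delta.\]
This set is compact and convex, and it contains $\delta\one_{[N]}$.

\medskip\noindent\textbf{Step 1: $\one_A$ is far from $\mc{G}$.}
Counting pairs with $1\le x\le N/2$ and $0\le y\le N/(2k)$ shows that $\Lambda_k(\one_{[N]})\ge1/(100k)$. For $g\in\mc{G}$, the function $g_0=g/((1+c)\delta)$ satisfies $0\le g_0\le\one_{[N]}$ and $\mb{E}(\one_{[N]}-g_0)\le c/2$. By telescoping and the first bound in Lemma~\ref{lem:von-neumann},
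\[\Lambda_k(g)\ge\delta^k\Lambda_k(g_0)\ge\delta^k\Big(\frac1{100k}-\frac{kc}2\Big)=\frac{\delta^k}{200k}.\]
Since $p>2N$, a progression modulo $p$ that lies in $[N]$ is a progression of integers. Hence $\Lambda_k(\one_A)=|A|/p^2\le1/N\le\delta^k/(400k)$. Telescoping with the second bound in Lemma~\ref{lem:von-neumann} gives
\[\snorm{\one_A-g}_{U^s}\ge\eta:=\frac{\delta^k}{400k^2}\qquad\text{for all }g\in\mc{G}.\]

\medskip\noindent\textbf{Step 2: A separating dual function.}
Choose $g\in\mc{G}$ minimizing this norm, and put
\[f=\one_A-g,\qquad D(x)=\mb{E}_{h\in\mb{F}_p^s}\prod_{\emptyset\ne\omega\subseteq[s]}f(x+h(\omega)).\]
Let $g'\in\mc{G}$. By convexity of $\mc{G}$, the polynomial $t\mapsto\snorm{f+t(g-g')}_{U^s}^{2^s}$ attains its minimum over $[0,1]$ at $t=0$. Its derivative there is $2^s\langle g-g',D\rangle$, by the symmetry between the $2^s$ factors. This derivative is nonnegative, so
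\begin{equation}\label{eq:separate}
\langle\one_A-g',D\rangle\ge\langle f,D\rangle=\snorm{f}_{U^s}^{2^s}\ge\eta^{2^s}\qquad\text{for all }g'\in\mc{G}.
\end{equation}

\medskip\noindent\textbf{Step 3: Increment on a progression.}
As a periodic function on $\mb{Z}$, $D$ is a dual function of order $s$ and range $p$. Let $C'$ be the constant of Lemma~\ref{lem:dual}, and set
\[H=p,\qquad Q=\lceil2\eta^{-2^s}\rceil\le(2/\delta)^{O_k(1)},\qquad L=\lfloor N^{1/Q^{C'}}\rfloor.\]
Since the first alternative fails and $C$ is large, we have $L\ge N^{(\delta/2)^C}>2$. Also $H\ge L^{Q^{C'}}$ and $N\ge H/Q$. So Lemma~\ref{lem:dual} provides a partition of $[N]$ into progressions of length at least $L$, together with a function $D^\ast$.

For $x\in[N]$ let $g'(x)$ be the density of $A$ on the progression containing $x$, and let $g'$ vanish elsewhere. Since the third alternative fails, $g'\in\mc{G}$. The function $\one_A-g'$ sums to zero on each progression, and so
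\[\langle\one_A-g',D\rangle=\frac1p\sum_{x\in[N]}(\one_A(x)-g'(x))(D(x)-D^\ast(x))\le\frac1Q<\eta^{2^s}.\]
This contradicts \eqref{eq:separate}.
\end{proof}

\end{document}
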